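\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\B}{\mathrm B}
\newcommand{\e}{\mathbf e}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sQ}{\mathsf Q}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\SO}{SO}

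\begin{document}

\title[Asymptotic mapping class groups]{Finiteness properties and homology of asymptotic mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $g\ge2$, the asymptotic mapping class groups $\Bc_g$ and $\Hc_g$ of Aramayona--Funar are extensions of the mapping class group of the closed surface $S_g$ by an acyclic group of type $F_\infty$. In every genus, we characterize their normal subgroups of type $F_n$, and we show that they have the homology of $\B\Diff(S_g)$ in all degrees.

We deduce that the full mapping class group of $S_g$ minus a Cantor set has this homology as well. We also prove that $\Bc_g$ and $\Hc_g$ are isomorphic, and that the braided Thompson group is acyclic.
\end{abstract}

\maketitle

\section{Introduction}

Let $S_g$ be the closed oriented surface of genus $g\ge0$, and let $\Sigma_g$ be the complement in $S_g$ of a Cantor set $C$. The uncountable group $\Mod(\Sigma_g)$ contains two countable subgroups $\Bc_g<\Hc_g$, called \emph{asymptotic mapping class groups}. Their elements respect a fixed self-similar structure near $C$, up to half-turns in the case of $\Hc_g$; the definitions are given in Section~\ref{sec:groups}. They were introduced by Funar--Kapoudjian \cite{FK} and Funar--Nguyen \cite{FN} in genus zero, and by Aramayona--Funar \cite{AF} in general.

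Aramayona--Funar proved that these groups are finitely presented \cite[Theorem 1.2]{AF}, and that in degrees $k\le 2g/3$ their homology is the stable homology of the mapping class group \cite[Theorem 1.4]{AF}. Finite presentability was later upgraded to type $F_\infty$ by Aramayona--Bux--Flechsig--Petrosyan--Wu \cite{ABFPW}; see also \cite{DZ} on explicit presentations of groups of this kind. To our knowledge, the range $k\le 2g/3$ has not been improved.

Much of this work exploits the action on $C$, which maps $\Bc_g$ onto Thompson's group $V$. Here we concentrate on the other natural quotient. Filling in $C$ gives a short exact sequence
\[
1\to \Kc_g\to\Bc_g\to\Mod(S_g)\to1 .
\]
We will see that the kernel affects neither finiteness properties nor, when $g\ge2$, homology.

\subsection{Results}
A space or a group is \emph{acyclic} if it has the integral homology of a point.

\begin{theorem}\label{thm:main}
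For every $g\ge2$, both $\Bc_g$ and $\Hc_g$ are extensions of $\Mod(S_g)$ by an acyclic group of type $F_\infty$.
\end{theorem}

In particular, every subgroup of $\Mod(S_g)$ has the same homology and the same finiteness properties $F_n$ as its preimage in $\Bc_g$. Each half of Theorem~\ref{thm:main} has a more precise form that is valid in every genus. We state these for $\Bc_g$; by Theorem~\ref{thm:conj} below, they hold for $\Hc_g$ too.

\subsubsection{Finiteness properties}
The following extends the theorem of \cite{ABFPW} from $\Bc_g$ to all of its normal subgroups.

\begin{theorem}\label{thm:fin}
Let $g\ge0$ and $n\ge1$. The group $\Kc_g$ is of type $F_\infty$. A nontrivial normal subgroup $N$ of $\Bc_g$ is of type $F_n$ if and only if $N$ contains $\Kc_g$ and $N/\Kc_g$ is of type $F_n$.
\end{theorem}

The first assertion is a short deduction from the cube complex of \cite{ABFPW}. The second uses our homological results, and involves an analogue for $\Bc_g$ of the Purity Theorem of Calegari--Chen \cite{CC2}.

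\subsubsection{Homology}
The group $\Bc(S)$ is defined for any compact connected oriented surface $S$ with finitely many marked points, and $\Bc_g=\Bc(S_g)$. Let $\Diff(S)$ be the group of orientation-preserving diffeomorphisms fixing $\partial S$ pointwise and preserving the marked set. In Section~\ref{sec:diff} we describe a natural map of classifying spaces
\[
\beta\colon \B\Bc(S)\to\B\Diff(S),
\]
which induces the forgetful homomorphism $\Bc(S)\to\Mod(S)$ on $\pi_1$. The central result of the paper is:

\begin{theorem}\label{thm:hom}
The homotopy fibre of $\beta$ is acyclic. Consequently, $\beta$ induces an isomorphism on homology in every degree, with coefficients in any $\Mod(S)$-module.
\end{theorem}

\subsubsection{The full mapping class group}
Let $\Sigma=S-C$. Calegari--Chen proved that $H_1(\Mod(\Sigma))\cong H_1(\Mod(S))$ for finite-type surfaces \cite{CC2}, and that $H_2(\Mod(\Sigma_0))\cong\Z/2$ \cite{CC1}. Palmer--Wu \cite{PW} proved that $\Mod(\Sigma)$ is acyclic when $S$ is a disc, and deduced its homology when $S$ is a plane; they also mention work in progress by Calegari--Chen--Wahl on related topics, which we have not seen. Using the theorem of Palmer--Wu, we treat every $S$.

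\begin{theorem}\label{thm:big}
The inclusion $\Bc(S)\to\Mod(\Sigma)$ induces an isomorphism on homology in every degree, with coefficients in any $\Mod(S)$-module.
\end{theorem}

\begin{corollary}\label{cor:all}
For every $g\ge0$ and every $k$,
\[
H_k(\Bc_g;\Z)\cong H_k(\Hc_g;\Z)\cong H_k(\Mod(\Sigma_g);\Z)\cong H_k(\B\Diff(S_g);\Z).
\]
The last group is $H_k(\Mod(S_g);\Z)$ if $g\ge2$, and $H_k(\B\SO(3);\Z)$ if $g=0$.
\end{corollary}

For example, the rational cohomology of $\Bc_0$, or of $\Mod(\Sigma_0)$, is a polynomial ring on a class of degree $4$. Theorem~\ref{thm:hom} also shows that $\Kc_0$ and $\Kc_1$ have the homology of $\B\SO(3)$ and of $\B(S^1\times S^1)$. Hence $\Kc_g$ is acyclic exactly when $g\ge2$.

\subsubsection{The isomorphism problem}
Whether $\Bc_g$ and $\Hc_g$ are isomorphic was asked in \cite[Question 1.7]{AF} and again in \cite[Question 5.36]{AV}. Their images in the homeomorphism group of $C$ are conjugate, by Bleak--Donoven--Jonu\v sas \cite{BDJ}. We observe that the idea behind that result works on the surface as well.

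\begin{theorem}\label{thm:conj}
The groups $\Bc(S)$ and $\Hc(S)$ are conjugate in $\Mod(\Sigma)$, by an element with trivial image in $\Mod(S)$. In particular, $\Bc_g\cong\Hc_g$ for every $g\ge 0$.
\end{theorem}

\subsubsection{Braided Thompson groups}
Szymik--Wahl \cite{SzW} proved that $V$ is acyclic. Skipper--Wu \cite{SW} identified the groups $\Bc$ and $\Hc$ of a disc with the ribbon Thompson groups $RV^+_{2,1}$ and $RV_{2,1}$, and proved homological stability for them. They also record the question of whether the braided Thompson group $bV$ of Brin \cite{Brin} and Dehornoy \cite{Deh} is acyclic.

\begin{theorem}\label{thm:bV}
The groups $bV$, $RV^+_{2,1}$ and $RV_{2,1}$ are acyclic.
\end{theorem}

\medskip
\noindent{\bf Strategy.} We model the homotopy fibre of $\beta$ by configurations of discs in $S$, in which a disc may split into two. This is a parametrized version of the cube complexes of Stein \cite{Stein} and Farley \cite{Farley}. Splitting a disc amounts to keeping it and creating a new one beside it. We compare this model with a second one, in which new discs may be created anywhere, and which is acyclic for elementary reasons. Homological stability for configuration spaces shows that the comparison is a homology isomorphism. Neither Harer stability nor the acyclicity of $V$ is used.

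\medskip
\noindent{\bf Plan of the paper.} Section~\ref{sec:prelim} collects background. Section~\ref{sec:groups} defines the groups and proves Theorem~\ref{thm:conj}. The model is built in Section~\ref{sec:diff}, and Theorem~\ref{thm:hom} is proved in Section~\ref{sec:hom}. Theorems~\ref{thm:bV} and~\ref{thm:big} are proved in Sections~\ref{sec:bV} and~\ref{sec:big}, and Theorems~\ref{thm:fin} and~\ref{thm:main} in Section~\ref{sec:fin}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Surfaces}
Throughout, $S$ is a compact connected oriented surface with a finite, possibly empty, set of interior marked points. We write $M$ for the interior of $S$ minus the marked points. Self-homeomorphisms and isotopies preserve the orientation and the marked set, and fix the boundary pointwise. By \cite{Smale,EE,ES}, the components of $\Diff(S)$ are contractible if $\partial S\ne\emptyset$ or $\chi(M)<0$. Moreover, $\Diff(S_0)\simeq\SO(3)$, and the identity component of $\Diff(S_1)$ is homotopy equivalent to a torus.

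\subsection{Discs and flags}
Let $\D\subset\mathbb C$ be the closed unit disc, and let $U\subset M$ be open. A \emph{disc} in $U$ is a smooth orientation-preserving embedding $e\colon\D\to U$. Let $E_n(U)$ be the space of ordered $n$-tuples of discs with disjoint images. A \emph{flag} is a tangent ray, and $\Conf_n(U)$ is the space of sets of $n$ flags with distinct base points in $U$.

Put $p=-2/3\in\D$, and let $\phi(e)$ be the flag spanned by $\frac{\partial e}{\partial x}(p)$. We use two standard facts.
\begin{itemize}
\item[(D1)] The map $\phi\colon E_n(U)/\Sy_n\to\Conf_n(U)$ is a weak equivalence, and so is its ordered version.
\item[(D2)] Every orbit map $\Diff(S)\to E_n(M)$ is a surjective fibre bundle \cite{Palais}.
\end{itemize}

The following theorem goes back to McDuff \cite{McDuff} and Segal \cite{Segal}. An open orientable surface is parallelizable, so flags in it are points labelled by $S^1$, and the version for labelled points is \cite[Theorem A]{RW}.

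\begin{theorem}[\cite{McDuff,Segal,RW}]\label{thm:stab}
Let $U$ be the interior of a compact connected oriented surface with nonempty boundary. Let $U'\subset U$ be the complement of a closed collar $S^1\times[0,\infty)$ of an end, and let $v$ be a flag based in this collar. Then
\[
\Conf_n(U')\to\Conf_{n+1}(U),\qquad A\mapsto A\cup\{v\},
\]
induces an isomorphism on $H_i(-;\Z)$ for $2i\le n$. The same holds with points in place of flags.
\end{theorem}

\subsection{Finiteness properties}\label{subsec:Fn}
If a normal subgroup $K$ of $G$ is of type $F_\infty$, then $G$ is of type $F_n$ if and only if $G/K$ is \cite[Section 7.2]{Geo}. If $G$ acts cellularly and cocompactly on an $n$-connected CW complex with cell stabilizers of type $F_\infty$, then $G$ is of type $F_n$ \cite{Brown}.

\section{Asymptotic mapping class groups}\label{sec:groups}

\subsection{The groups $\Bc(S)$ and $\Hc(S)$}
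Identify $\D$ with a fixed disc in $M$, and define self-embeddings of $\D$ by
\[
\lambda_0(z)=\frac{z-2}{4},\qquad \lambda_1(z)=\frac{z+2}{4},\qquad \rho(z)=-z .
\]
Note that $\lambda_0(p)=p$ and $\rho\lambda_0=\lambda_1\rho$. For a binary word $w=i_1\dots i_r$, put $\lambda_w=\lambda_{i_1}\cdots\lambda_{i_r}$ and $\D_w=\lambda_w(\D)$. Let $C=\bigcap_r\bigcup_{|w|=r}\D_w$ and $\Sigma=S-C$. We extend homeomorphisms of $\Sigma$ over $C$ without comment.

A \emph{partition} is a finite set $W$ of words such that the discs $\D_w$, $w\in W$, are disjoint and cover $C$. Any two partitions have a common refinement. We write $Z_W$ for the compact surface obtained from $S$ by deleting the interiors of these discs.

\begin{definition}
A homeomorphism $f$ is \emph{asymptotically quasi-rigid} if there are a bijection $w\mapsto w'$ between two partitions, and $\epsilon_w\in\{0,1\}$, such that $f\lambda_w=\lambda_{w'}\rho^{\epsilon_w}$ for all $w$. It is \emph{asymptotically rigid} if one can take every $\epsilon_w=0$. The mapping classes of such homeomorphisms form subgroups $\Hc(S)$ and $\Bc(S)$ of $\Mod(\Sigma)$, respectively.
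\end{definition}

The circles $\partial\D_w$, the real axis and the upper half-plane provide the curves, the arcs and the visible side of a rigid structure in the sense of \cite{AF}. A homeomorphism $\D_w-C\to\D_{w'}-C$ that preserves the orientation, the curves and the arcs is isotopic to $\lambda_{w'}\rho^\epsilon\lambda_w^{-1}$, where $\epsilon=0$ exactly when it preserves the visible side. Thus $\Bc(S_g)=\Bc_g$ and $\Hc(S_g)=\Hc_g$; compare \cite{ABFPW,SW}.

The groups $\Mod(Z_W)$ inject into $\Mod(\Sigma)$, and we denote their union by $\Mod_c(\Sigma)$. As in \cite[Proposition 4.2]{AF}, the action on $C$ gives an exact sequence
\begin{equation}\label{eq:V}
1\to\Mod_c(\Sigma)\to\Bc(S)\to V\to1 .
\end{equation}
We write $\Bc(\D)$ for the group of asymptotically rigid mapping classes of $\D-C$. Adding a collar identifies it with $\Bc(S)$ for $S$ a larger disc.

\subsection{The two groups are conjugate}

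\begin{proof}[Proof of Theorem~\ref{thm:conj}]
Put $\mu_0=\lambda_0$ and $\mu_1=\lambda_1\rho$, so that $\rho\mu_0=\mu_1$ and $\rho\mu_1=\mu_0$. Define $\mu_w$ by composition. Then $\mu_w$ equals $\lambda_{\bar w}$ or $\lambda_{\bar w}\rho$, where $w\mapsto\bar w$ is an automorphism of the rooted binary tree.

Call $f$ \emph{$\mu$-rigid} if $f\mu_w=\mu_{w'}$ for some bijection $w\mapsto w'$ of partitions. Such an $f$ is asymptotically quasi-rigid. Conversely, an asymptotically quasi-rigid $f$ satisfies $f\mu_w=\mu_{w'}\rho^{\delta_w}$ for some bijection of partitions and some $\delta_w\in\{0,1\}$. Then $f\mu_{wi}=\mu_{w'j}$ with $j\equiv i+\delta_w \pmod 2$, so $f$ is $\mu$-rigid. Hence $\Hc(S)$ is the group of $\mu$-rigid mapping classes.

Let $T=\D-\operatorname{int}(\D_0\cup\D_1)$, a $\rho$-invariant pair of pants. Choose a homeomorphism $h_0$ of $T$ that is the identity on $\partial\D$ and satisfies $h_0\lambda_i=\mu_i$ on $\partial\D$ for $i=0,1$. Define $h$ to be the identity outside $\D$, and $\mu_wh_0\lambda_w^{-1}$ on $\lambda_w(T)$. These formulas agree on the common boundary circles, and the pairs of pants $\mu_w(T)=\lambda_{\bar w}(T)$ tile $\D-C$. So $h$ is a homeomorphism of $\Sigma$.

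By construction, $h\lambda_w=\mu_wh$ on $\D-C$ for every $w$. Therefore $f\lambda_w=\lambda_{w'}$ if and only if $(hfh^{-1})\mu_w=\mu_{w'}$, which proves that $h\Bc(S)h^{-1}=\Hc(S)$. Since $h$ is supported in $\D$, it is trivial in $\Mod(S)$ by the Alexander trick.
\end{proof}

\section{The relation with diffeomorphism groups}\label{sec:diff}

In this section we define $\beta$ and give a chain model for its homotopy fibre.

\subsection{The map $\beta$}
Let $\Dc$ be the singular simplicial group of $\Diff(S)$, so that $\Dc_q$ consists of the continuous families $f=(f_t)_{t\in\Delta^q}$ of diffeomorphisms. Let $\Gc_q<\Dc_q$ consist of the families for which there is a bijection of partitions $w\mapsto w'$ with $f_t\lambda_w=\lambda_{w'}$ for all $w$ and all $t$. These form a simplicial subgroup $\Gc<\Dc$.

\begin{lemma}\label{lem:G}
The map from $\Gc$ to the discrete group $\Bc(S)$ that records the mapping class is a weak equivalence.
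\end{lemma}

\begin{proof}
The composite $\Gc\to V$ is onto. Its kernel is the directed union, over partitions $W$, of the singular complexes of the groups of diffeomorphisms fixing every $\D_w$, $w\in W$, pointwise. Such a group is weakly equivalent to $\Diff(Z_W)$, and hence to $\Mod(Z_W)$, because $\partial Z_W\ne\emptyset$. So the kernel maps to $\Mod_c(\Sigma)$ by a weak equivalence. Now compare with \eqref{eq:V}.
\end{proof}

We define $\beta$ as the composite $\B\Bc(S)\simeq\B\Gc\to\B\Dc\simeq\B\Diff(S)$. Its homotopy fibre is the simplicial set of cosets $\Dc/\Gc$.

\subsection{Splitting discs}
A \emph{$q$-disc} is a continuous family of discs in $M$ parametrized by $\Delta^q$. A \emph{$q$-system} is a finite set $\e$ of $q$-discs whose images are disjoint at each parameter value. For $J\subset\e$, let $\e[J]$ be obtained by replacing every $e\in J$ with the two $q$-discs $e\lambda_0$ and $e\lambda_1$. An \emph{expansion} of $\e$ is the result of finitely many such operations. Expansions of $\e$ correspond to choices of a partition for each element of $\e$, so any two of them have a common expansion.

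Fix $m\ge1$. Let $X_q^m$ be the cube complex whose vertices are the $q$-systems with at least $m$ elements, and which has a $|J|$-cube with vertex set $\{\e[I]\mid I\subset J\}$ for every vertex $\e$ and every $J\subset \e$. The simplicial operators preserve the cardinality of systems and act on these complexes by cubical maps.

\begin{lemma}\label{lem:stein}
Every component of $X^m_q$ is contractible, and there are bijections $\pi_0(X_q^m)\cong\Dc_q/\Gc_q$ compatible with the simplicial operators.
\end{lemma}

\begin{proof}
The first claim is the usual one for Stein--Farley complexes, and we include a proof. Having a common expansion is an equivalence relation on vertices, and its classes are the vertex sets of the components.

Let $X(\e)$ be the subcomplex spanned by the expansions of a vertex $\e$, and build it by adding vertices in order of cardinality. A vertex $\mathbf u\neq\e$ is the top vertex of a unique maximal cube of $X(\e)$, obtained by undoing all terminal splittings at once. This cube has positive dimension, so it collapses onto the union of its faces that miss $\mathbf u$. Hence $X(\e)$ is contractible.

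Suppose that $\mathbf u$ and $\mathbf v$ are both common expansions of $\e$ and $\e'$. Delete from $\mathbf u\cup\mathbf v$ every element of the form $e\lambda_w$ with $e\in\mathbf u\cup\mathbf v$ and $w$ nonempty. The result is again a common expansion of $\e$ and $\e'$, and it expands to both $\mathbf u$ and $\mathbf v$. So two vertices in the same component have a least common expansion $\e''$, and $X(\e)\cap X(\e')=X(\e'')$. Each component is thus covered by subcomplexes $X(\e)$ all of whose finite intersections are contractible. By the nerve lemma, it is contractible.

For a partition $W$ with $|W|\ge m$, let $\e_W$ be the constant system $\{\lambda_w\}_{w\in W}$. All the $\e_W$ lie in one component. By (D2), every vertex has the form $f\e_W$ with $f\in\Dc_q$, so $\Dc_q$ acts transitively on components. Finally, $f\e_W$ and $\e_W$ have a common expansion precisely when $f\in\Gc_q$.
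\end{proof}

Let $\sX^m$ be the first-quadrant double complex whose term in bidegree $(j,q)$ is the group of cellular $j$-chains of $X_q^m$. The homology of a double complex will always mean that of its total complex. By Lemma~\ref{lem:stein},
\begin{equation}\label{eq:X}
H_*(\sX^m)\cong H_*(\Dc/\Gc;\Z)\qquad\text{for every }m\ge1 .
\end{equation}

We can also read $\sX^m$ with $j$ fixed. Let $E_{n,j}=E_n(M)/(\Sy_j\times\Sy_{n-j})$ be the space of pairs $(\e,J)$, where $\e$ is a set of $n$ disjoint discs and $J\subset\e$ has $j$ elements. Since $E_n(M)\to E_{n,j}$ is a covering, the $j$-cubes of $X^m_q$ are the singular $q$-simplices of the spaces $E_{n,j}$ with $n\ge m$. An orientation of a cube is an ordering of $J$ up to even permutations. Writing $\Z^\pm$ for the corresponding sign local system, we get
\begin{equation}\label{eq:Xcol}
\sX^m_{j,*}=\bigoplus_{n\ge m}C_*(E_{n,j};\Z^\pm).
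\end{equation}

\section{Homology in all degrees}\label{sec:hom}

In this section we prove Theorem~\ref{thm:hom}.

\subsection{Adding flags}
A \emph{$q$-flag} is a continuous family of flags in $M$ parametrized by $\Delta^q$. A \emph{$q$-configuration} is a finite, possibly empty, set of $q$-flags whose base points are distinct at each parameter value.

For $m\ge0$, let $Y_q^m$ be the cube complex whose vertices are the $q$-configurations with at least $m$ elements. It has a $|B|$-cube $(A,B)$ with vertex set $\{A\cup I\mid I\subset B\}$ whenever $A\sqcup B$ is a $q$-configuration and $|A|\ge m$. Let $\sY^m$ be the double complex of cellular chains of the $Y_q^m$. As before,
\begin{equation}\label{eq:Ycol}
\sY^m_{j,*}=\bigoplus_{n\ge m}C_*(F_{n,j};\Z^\pm),
\end{equation}
where $F_{n,j}$ is the space of pairs $(A,B)$ with $|A|=n$, $|B|=j$ and $A\sqcup B\in\Conf_{n+j}(M)$. The local system records the sign of the permutation of $B$.

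\begin{proposition}\label{prop:Y}
For every $m\ge0$, the double complex $\sY^m$ has the homology of a point.
\end{proposition}

\begin{proof}
The complex $Y^0_q$ is a union of cubes containing the vertex $\emptyset$, and it contracts linearly to this vertex. This proves the case $m=0$. It remains to show that $\sQ=\sY^n/\sY^{n+1}$ has zero homology for each $n\ge0$.

The generators of $\sQ$ are the oriented cubes $(A,b_1\wedge\dots\wedge b_j)$ with $|A|=n$ and $j\ge0$. The faces that enlarge $A$ vanish in $\sQ$, so the cellular differential is
\[
\partial(A,b_1\wedge\dots\wedge b_j)=\sum_{l=1}^j(-1)^l\,(A,b_1\wedge\dots\wedge\widehat{b_l}\wedge\dots\wedge b_j).
\]
Choose flags $v_1,v_2,\dots$ with distinct base points $x_1,x_2,\dots$, and regard them as constant $q$-flags for every $q$. For each $r$, define two sub-double-complexes $\sQ'_r\subset\sQ_r\subset\sQ$:
\begin{itemize}
\item $\sQ'_r$ is spanned by the cubes $(A,B)$ in which no flag is ever based at $x_r$;
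\item $\sQ_r$ is spanned by these, together with the cubes for which $v_r\in B$.
\end{itemize}

The map $s(A,\omega)=(A,v_r\wedge\omega)$, understood as zero if $v_r\in B$, is well defined on $\sQ_r$. It commutes with the face maps and satisfies $\partial s+s\partial=-\mathrm{id}$. It also preserves $\sQ_r\cap\sQ_{r'}$ for every $r'$. Hence every finite intersection of the $\sQ_r$ has zero homology. These subcomplexes are spanned by subsets of one basis, so intersection distributes over their sums. By the Mayer--Vietoris sequence and induction, every finite sum of them has zero homology, and therefore so does $\sum_r\sQ_r$.

On the other hand, the open sets of configurations that miss $x_r$, for $r\ge1$, cover $F_{n,j}$. By the theorem on small singular chains, $\sum_r\sQ_r'\to\sQ$ is a quasi-isomorphism for each fixed $j$, and hence on total complexes. This map factors through $\sum_r\sQ_r$. So $H_*(\sQ)=0$.
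\end{proof}

\subsection{Comparing the two models}
Since $\lambda_0$ fixes $p$ and has positive real derivative, we have $\phi(e\lambda_0)=\phi(e)$ for every disc $e$. Writing $J\lambda_1=\{e\lambda_1\mid e\in J\}$, it follows that
\[
\phi(\e[J])=\phi(\e)\sqcup\phi(J\lambda_1).
\]
Thus $\e\mapsto\phi(\e)$ extends to a cubical map $X^m_q\to Y^m_q$, which takes each cube isomorphically to a cube and commutes with the simplicial operators. We obtain a map of double complexes $\Phi\colon\sX^m\to\sY^m$. In terms of \eqref{eq:Xcol} and \eqref{eq:Ycol}, it is induced by the continuous maps
\[
\Phi_{n,j}\colon E_{n,j}\to F_{n,j},\qquad(\e,J)\mapsto\big(\phi(\e),\phi(J\lambda_1)\big).
\]

\begin{proposition}\label{prop:compare}
If $n\ge j+2i+2$, then $\Phi_{n,j}$ induces an isomorphism on $H_i(-;\Z^\pm)$.
\end{proposition}

\begin{proof}
For $j=0$ this is (D1). Let $j\ge1$, and consider the commutative square
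\[
\begin{CD}
E_{n,j}@>\Phi_{n,j}>>F_{n,j}\\
@VVV @VVV\\
E_{j,j}@>>>\Conf_j(M).
\end{CD}
\]
The vertical maps are $(\e,J)\mapsto J$ and $(A,B)\mapsto B$, and the bottom map is $J\mapsto\phi(J\lambda_1)$. As $\lambda_1$ is isotopic to the identity through self-embeddings of $\D$, the bottom map is a weak equivalence of connected spaces by (D1). Both local systems are pulled back from $\Conf_j(M)$.

The right-hand map is a Fadell--Neuwirth fibre bundle. Applying $\phi$ to every disc takes the left-hand map, together with its fibre, to another such bundle by weak equivalences. So the fibre of the left-hand map is also its homotopy fibre. By comparison of Serre spectral sequences, it suffices to show that the map on fibres is an integral homology isomorphism in degrees at most $i+1$.

Fix $J=\{e_1,\dots,e_j\}$, put $y_l=e_l\lambda_1(p)$, and for $0\le l\le j$ let
\[
M_l=M-\big(\{y_1,\dots,y_l\}\cup e_{l+1}(\D)\cup\dots\cup e_j(\D)\big).
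\]
The two fibres are $E_{n-j}(M_0)/\Sy_{n-j}$ and $\Conf_n(M_j)$. The map between them is the weak equivalence $\phi$ followed by
\[
\Conf_{n-j}(M_0)\to\Conf_{n-j+1}(M_1)\to\dots\to\Conf_n(M_j),
\]
where the $l$-th arrow adds the flag $\phi(e_l)$. Now $M_l-M_{l-1}=e_l(\D)-\{y_l\}$ is a closed collar of an end of the connected surface $M_l$. It contains the base point $e_l(p)$ of $\phi(e_l)$, because $\lambda_1(p)\ne p$. Since $2(i+1)\le n-j$, Theorem~\ref{thm:stab} applies to every arrow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
Fix $k\ge0$ and take $m=3k+5$. By \eqref{eq:Xcol}, \eqref{eq:Ycol} and Proposition~\ref{prop:compare}, the map $\sX^m_{j,*}\to\sY^m_{j,*}$ is an isomorphism on $H_i$ whenever $i,j\le k+1$. Filtering both double complexes by $j$, we deduce that $H_k(\sX^m)\cong H_k(\sY^m)$. By \eqref{eq:X} and Proposition~\ref{prop:Y}, the group $H_k(\Dc/\Gc;\Z)$ is therefore that of a point. As $k$ was arbitrary, $\Dc/\Gc$ is acyclic. The second assertion follows from the Serre spectral sequence of $\beta$.
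\end{proof}

\begin{corollary}\label{cor:disc}
The group $\Bc(\D)$ is acyclic, and $\Kc_g$ is perfect for every $g\ge0$. If $g\ge2$, then $\Kc_g$ is acyclic.
\end{corollary}

\begin{proof}
The diffeomorphism group of a disc is contractible, which gives the first claim. For $S=S_g$, the long exact sequence of $\beta$ shows that $\Kc_g$ is a quotient of the perfect group $\pi_1(\Dc/\Gc)$. If $g\ge2$, then $\B\Diff(S_g)$ is aspherical, so $\Dc/\Gc$ is a $K(\Kc_g,1)$.
\end{proof}

\section{The braided Thompson group}\label{sec:bV}

In this section, $S=\{|z|\le2\}\subset\mathbb C$. We call a disc \emph{parallel} if it has the form $z\mapsto az+b$ with $a>0$.

Suppose that $f\in\Diff(S)$ and that $f\lambda_w$ is parallel for each $w$ in a partition $W$. Along an isotopy from the identity to $f$, the horizontal direction on $\D_w$ makes an integer number $\tau_w(f)$ of turns. It does not depend on the isotopy, and it is inherited by the subdiscs of $\D_w$ when $W$ is refined.

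If $f$ is asymptotically rigid, the isotopy traces out a ribbon braid between two partitions. This is the identification $\Bc(S)\cong RV^+_{2,1}$ of \cite{SW}. Under it, $bV$ is the subgroup of elements whose ribbons are untwisted, that is, for which all $\tau_w$ vanish.

\begin{proof}[Proof of Theorem~\ref{thm:bV}]
The ribbon groups are acyclic by Corollary~\ref{cor:disc} and Theorem~\ref{thm:conj}, so we turn to $bV$. For a partition $W$, let $P_W\subset\Diff(S)$ consist of those $f$ with $f\lambda_w$ parallel for all $w\in W$. Let $\Pc\subset\Dc$ be the directed union of the singular complexes of the $P_W$. It is invariant under right multiplication by $\Gc$.

Repeat Sections~\ref{sec:diff} and~\ref{sec:hom} using only parallel discs and only flags pointing in the positive real direction. Such flags are simply points, and (D1) remains true, by shrinking discs. Expansions of parallel systems are parallel, and a system $f\e_W$ is parallel exactly when $f$ is a singular simplex of $P_W$. So the proof of Lemma~\ref{lem:stein} gives contractible components, now indexed by $\Pc_q/\Gc_q$. The proofs of Propositions~\ref{prop:Y} and~\ref{prop:compare} are unchanged, with Theorem~\ref{thm:stab} applied to points. We conclude that $\Pc/\Gc$ is acyclic.

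It remains to identify $\Pc/\Gc$. Let $n=|W|$, and let $E_n^{\parallel}\subset E_n(M)$ be the subspace of parallel tuples. Then $P_W$ is the preimage of $E_n^\parallel$ under a bundle $\Diff(S)\to E_n(M)$ with contractible total space. It is therefore the homotopy fibre of the inclusion
\[
E_n^\parallel\to E_n(M)\simeq E_n^\parallel\times(S^1)^W .
\]
Hence $(\tau_w)_{w\in W}\colon P_W\to\Z^W$ is a weak equivalence. Passing to the union, the components of $\Pc$ are contractible, and the component of the identity is the one on which all $\tau_w$ vanish.

Since $\Gc$ acts freely on $\Pc$, Lemma~\ref{lem:G} identifies $\Pc/\Gc$ with the homotopy quotient of the set $\pi_0(\Pc)$ by $\Bc(S)$. This quotient is connected, so it is a classifying space for the stabilizer of the component of the identity. That stabilizer is $bV$.
\end{proof}

\section{The full mapping class group}\label{sec:big}

We return to an arbitrary surface $S$ and prove Theorem~\ref{thm:big}. We need the following result.

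\begin{theorem}[\cite{PW}]\label{thm:PW}
The group $\Mod(\D-C)$ is acyclic.
\end{theorem}

The passage from the disc to $S$ rests on a lemma about abstract groups.

\begin{lemma}\label{lem:abstract}
Let $H<G$ be groups. Let $\Nc$ be a nonempty conjugation-invariant family of subgroups of $G$, any two of which contain a common member of $\Nc$. Suppose that, for every $N\in\Nc$, we have $G=HN$ and both $N$ and $H\cap N$ are acyclic. If every $N\in\Nc$ acts trivially on a $G$-module $L$, then $H_*(H;L)\to H_*(G;L)$ is an isomorphism.
\end{lemma}

\begin{proof}
The poset $\Nc$ is directed downwards, so its order complex is contractible, and $G$ acts on it by conjugation. Let $\sigma=(N_0<\dots<N_r)$ be a simplex. Its stabilizer $G_\sigma$ fixes it pointwise and contains $N_0$ as a normal subgroup. Since $G=HN_0$, the orbits $G\sigma$ and $H\sigma$ coincide, and $G_\sigma=H_\sigma N_0$. Hence $H_\sigma/(H\cap N_0)\cong G_\sigma/N_0$.

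Both kernels are acyclic and act trivially on $L$. By the Lyndon--Hochschild--Serre spectral sequence, $H_*(H_\sigma;L)\to H_*(G_\sigma;L)$ is an isomorphism. So the inclusion induces an isomorphism between the $E^1$-pages of the equivariant homology spectral sequences, which converge to $H_*(H;L)$ and $H_*(G;L)$.
\end{proof}

For a partition $W$ with $|W|\ge3$, let $N_W<\Mod(\Sigma)$ consist of the classes having a representative that is the identity on $Z_W$. Part (3) below expresses the density of $\Bc(S)$, which is known; compare \cite[Theorem 1.3]{AF} and \cite{SW}.

\begin{lemma}\label{lem:NW}
We have:
\begin{enumerate}
\item $N_W\cong\Mod(\D-C)^W$;
\item $\Bc(S)\cap N_W\cong\Bc(\D)^W$;
\item $\Mod(\Sigma)=\Bc(S)N_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Conjugating by the $\lambda_w$ and extending by the identity gives a surjection $\Mod(\D-C)^W\to N_W$. Suppose that $f$ is the identity on $Z_W$ and is trivial in $\Mod(\Sigma)$. Delete the marked points, and choose a base point on $\partial\D_w$. Then $f$ induces an inner automorphism of the free group $\pi_1(\Sigma)$ that fixes the nonabelian subgroup $\pi_1(Z_W)$ pointwise. This automorphism is therefore trivial. So $f$ acts trivially on the subgroup $\pi_1(\D_w-C)$. By the Alexander method \cite{HMV}, its restriction to $\D_w-C$ is isotopic to the identity relative to the boundary.

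(2) Let $b$ be an asymptotically rigid homeomorphism whose class lies in $N_W$. By isotopy extension, we can make $b$ the identity on $Z_W$ by an isotopy supported in a compact subset of $\Sigma$. This does not change $b$ near $C$, so the restrictions of the resulting map to the discs $\D_w$ are asymptotically rigid. The converse inclusion is clear.

(3) Let $f$ be a homeomorphism of $\Sigma$. Choose a partition $W'$ so fine that each of its discs lies in the interior of some $f(\D_w)$, $w\in W$, and each $f(\D_w)$ contains $k_w\ge2$ of them. Refine $W$ to a partition $W''$ having exactly $k_w$ discs in $\D_w$. Match these discs $\D_v$ with the discs $\D_{v'}$ of $W'$ in $f(\D_w)$.

Define $b$ to be $f$ on $Z_W$, and $\lambda_{v'}\lambda_v^{-1}$ on each $\D_v$. What remains of $\D_w$ and of $f(\D_w)$ are two discs with $k_w$ holes, so $b$ extends to a homeomorphism. It is asymptotically rigid, and $b^{-1}f$ is the identity on $Z_W$.
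\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:big}]
We apply Lemma~\ref{lem:abstract} to $\Bc(S)<\Mod(\Sigma)$, with $\Nc$ the family of all conjugates of the $N_W$. The subgroup $fN_Wf^{-1}$ contains $N_{W'}$ as soon as $Z_{W'}\supset f(Z_W)$, so any two members of $\Nc$ contain a common member.

By Lemma~\ref{lem:NW}(3), every member of $\Nc$ is conjugate to some $N_W$ by an element of $\Bc(S)$. It thus suffices to check the remaining hypotheses for the $N_W$. They follow from Lemma~\ref{lem:NW}, Theorem~\ref{thm:PW}, Corollary~\ref{cor:disc} and the K\"unneth formula. Finally, $N_W$ has trivial image in $\Mod(S)$ by the Alexander trick, so it acts trivially on every $\Mod(S)$-module.
\end{proof}

Corollary~\ref{cor:all} now follows from Theorems~\ref{thm:hom}, \ref{thm:big} and~\ref{thm:conj}.

\section{Finiteness properties of normal subgroups}\label{sec:fin}

In this section $S=S_g$. We write $K_W$ for the kernel of the surjection $\Mod(Z_W)\to\Mod(S_g)$. The following summarizes what we need from \cite{ABFPW}, where it is proved in order to show that $\Bc_g$ is of type $F_\infty$.

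\begin{theorem}[\cite{ABFPW}]\label{thm:ABFPW}
The group $\Bc_g$ acts cellularly on a contractible cube complex, in which every cube stabilizer contains a conjugate of some $\Mod(Z_W)$ with finite index. For every $n$, this complex has an invariant, cocompact, $n$-connected subcomplex.
\end{theorem}

\begin{proposition}\label{prop:K}
The group $\Kc_g$ is of type $F_\infty$.
\end{proposition}

\begin{proof}
Every cube stabilizer surjects onto $\Mod(S_g)$, so $\Kc_g$ has the same orbits of cubes as $\Bc_g$. In particular, it acts cocompactly on the subcomplexes of Theorem~\ref{thm:ABFPW}. Each cube stabilizer in $\Kc_g$ contains a conjugate of some $K_W$ with finite index.

Fill in the holes of $Z_W$ one at a time. The Birman exact sequence \cite[Section 4.2.5]{FM} shows that $K_W$ is an iterated extension of groups, each of which is cyclic or is the fundamental group of the unit tangent bundle of a compact aspherical surface. So $K_W$ is of type $F_\infty$, and the criterion of Section~\ref{subsec:Fn} applies.
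\end{proof}

For a nonempty word $w$, let $R_w<\Bc_g$ consist of the classes of asymptotically rigid homeomorphisms supported in $\D_w$. These subgroups are conjugate to one another in $\Bc_g$. They are quotients of $\Bc(\D)$, and hence perfect by Corollary~\ref{cor:disc}.

\begin{lemma}\label{lem:closure}
The normal closure of $R_w$ in $\Bc_g$ is $\Kc_g$.
\end{lemma}

\begin{proof}
Let $L$ be the normal closure. The Alexander trick gives $L\subset\Kc_g$. Since $V$ is simple \cite{CFP}, $L$ surjects onto $V$. By \eqref{eq:V}, the group $\Kc_g/L$ is therefore the directed union of the images of the $K_W$ with $|W|\ge3$.

Let $n=|W|\ge 3$. Pushing discs gives a homomorphism from the framed braid group $\pi_1(E_n(M)/\Sy_n)$ to $\Kc_g$, and its image contains $K_W$. The twist of a framing is sent into some $R_u$. Moreover, $W$ contains two words $u0$ and $u1$ with $u$ nonempty, and the half-twist exchanging the corresponding discs is sent into $R_u$.

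So the map to $\Kc_g/L$ factors through the quotient of the $n$-strand braid group of $S_g$ by the normal closure of a half-twist. This quotient is abelian, as one sees by setting the Artin generators equal to $1$ in Bellingeri's presentation \cite{Bel}. Hence $\Kc_g/L$ is abelian. Since $\Kc_g$ is perfect by Corollary~\ref{cor:disc}, we get $L=\Kc_g$.
\end{proof}

The next statement is the analogue of the Purity Theorem of \cite{CC2}. The proof uses Higman's commutator trick.

\begin{lemma}\label{lem:purity}
A normal subgroup $N$ of $\Bc_g$ either contains $\Kc_g$ or is contained in $\Mod_c(\Sigma_g)$.
\end{lemma}

\begin{proof}
Suppose that $f\in N$ acts nontrivially on $C$. Then $f$ has a representative that carries some $\D_w$ rigidly onto a disjoint disc $\D_{w'}$. For $a,b\in R_w$, the element $fa^{-1}f^{-1}$ lies in $R_{w'}$, so it commutes with $a$ and $b$. Therefore $[a,b]=[[a,f],b]\in N$. As $R_w$ is perfect, it is contained in $N$, and Lemma~\ref{lem:closure} gives $\Kc_g\subset N$.
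\end{proof}

\begin{lemma}\label{lem:notfg}
A finitely generated normal subgroup $N$ of $\Bc_g$ contained in $\Mod_c(\Sigma_g)$ is trivial.
\end{lemma}

\begin{proof}
We have $N<\Mod(Z_W)$ for some $W$ with $|W|\ge4$, so $N$ commutes with $R_w$ for $w\in W$. The centralizer of $N$ is normal in $\Bc_g$. By Lemma~\ref{lem:closure}, it contains $\Kc_g$, and in particular $K_W$.

Let $f\in N$, and cap the holes of $Z_W$ with punctured discs. The image of $f$ in the resulting pure mapping class group centralizes the point-pushing subgroup of a puncture, since that subgroup lies in the image of $K_W$. Conjugation on the point-pushing subgroup is the natural action on the fundamental group based at the puncture, and this action is faithful \cite[Chapter 8]{FM}. So the image of $f$ is trivial, and $f$ is a product of powers of Dehn twists about $\partial Z_W$.

The same argument applies to $W^+=\{w0,w1\mid w\in W\}$. The curves of $\partial Z_W\cup\partial Z_{W^+}$ are disjoint, essential and pairwise non-isotopic in $\Sigma_g$, so their Dehn twists form a basis of a free abelian group. Thus $f=1$.
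\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fin}]
The first assertion is Proposition~\ref{prop:K}. If $N$ contains $\Kc_g$, then Section~\ref{subsec:Fn} shows that $N$ is of type $F_n$ exactly when $N/\Kc_g$ is. If $N$ is nontrivial and does not contain $\Kc_g$, then it is not finitely generated, by Lemmas~\ref{lem:purity} and~\ref{lem:notfg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $g\ge2$, the group $\Kc_g$ is acyclic by Corollary~\ref{cor:disc}, and of type $F_\infty$ by Proposition~\ref{prop:K}. Theorem~\ref{thm:conj} transfers the result to $\Hc_g$.
\end{proof}

\end{document}
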